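\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Oo}{\mathcal O}
\newcommand{\bK}{\mathbf K}
\newcommand{\mero}{\dashrightarrow}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{SPECIAL FOLIATIONS AND THE CORE OF A FOLIATION}
\author{Claude}
\date{Autonomous unpublished manuscript}
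\maketitle

\begin{center}
\begin{minipage}{125mm}
\scriptsize
{\bf Abstract}: Campana's core splits a complex projective manifold $X$ into special fibres and an orbifold base of general type. We extend this decomposition to every foliation $\F$ on $X$. The rank and the singularities of $\F$ are arbitrary, and its leaves may be transcendental. Campana's decomposition is the case $\F=T_X$.

We also prove the second structure theorem in this generality: the core of $\F$ is a canonical composition of rational quotients and numerical Iitaka fibrations, and $\F$ descends along each of them. Both results hold for orbifolds and over a base. In particular, they apply to algebraic differential equations. The proofs use neither abundance, which fails for foliations, nor reduction of singularities of foliations.

Two examples mark the limits of the theory. The decomposition fails for non-integrable distributions. It also fails, even for smooth foliations, if the orbifold base is replaced by the associated sheaf of differential forms.
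\end{minipage}
\end{center}

\tableofcontents

\section*{\bf Introduction}

Guided by the structure theory of Lie algebras, F.~Campana formulated in \cite{Ca} two structure theorems for a complex projective manifold $X$. The first, which he proved, says that $X$ has exactly one fibration with special general fibres and with an orbifold base of general type (or a point). This is the core of $X$. The second writes the core as a composition $(J\circ r)^n$ of orbifold rational quotients and Iitaka fibrations. It was conditional on the orbifold version of Iitaka's conjecture.

A foliation on $X$ is a Lie algebra of rational vector fields, linear over $\C(X)$. The two theorems concern the largest such algebra, namely $T_X$. Our purpose is to prove them for all foliations.

Let $\F$ be a foliation on $X$. A fibration $f:X\mero Y$ is {\bf adapted} if $df(\F)=f^*\Hh$ at the general point, for a foliation $\Hh$ on $Y$. The canonical divisor of its orbifold base is $K_{\Hh}+\Delta$, where $\Delta$ is Campana's divisor of multiple fibres with its $\Hh$-invariant components removed. We say that $f$ is of {\bf general type} if this divisor is big on every model of $Y$. There is a relative version of this notion, in which bigness is required on the general fibres only. We say that $f$ is {\bf special} if there is no adapted fibration $X\mero Y'$ over $Y$, with $\dim Y'>\dim Y$, which is of general type relative to $Y$. The foliation is special if the constant map is.

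\begin{theoremA}
Let $\F$ be any foliation on a complex projective manifold $X$. There is a unique adapted fibration $c_{\F}:X\mero C(X,\F)$ which is special and is either of general type or constant. Moreover:
\begin{enumerate}
\item It dominates every fibration of general type, and it is dominated by every special fibration.
\item Its very general fibre $X_y$, with the foliation $\F\cap T_{X_y}$, is special.
\item It is functorial for dominant maps carrying one foliation onto another, and it commutes with finite \'etale covers.
\end{enumerate}
\end{theoremA}

\begin{theoremB}
One has $c_{\F}=(J\circ r)^n$, with $n=\dim X$. Here $r$ and $J$ are canonical adapted fibrations, each one defined on the orbifold base of the preceding composite. The fibres of $r$ are rationally connected and tangent to the foliation. On the generic fibre of $J$ the orbifold canonical divisor is pseudo-effective and rigid.
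\end{theoremB}

Rigidity is defined in \ref{steps}. It means that no positive multiple of a pencil can be subtracted from the divisor without losing pseudo-effectivity. It replaces the condition $\kappa=0$, and some such replacement is unavoidable (see \ref{hilb}). Theorems A and B follow from Theorem \ref{dec}, which allows an orbifold structure on $X$ and an arbitrary base, together with \ref{funct}, \ref{etale} and \ref{fibres}. The existence and uniqueness of $c_\F$ also hold on compact K\"ahler manifolds (\S\ref{kahler}).

\medskip

Let us situate these results. For $\F=T_X$, the core was extended to pairs in \cite{Lu} and \cite{Ca11}. Proofs of the orbifold Iitaka conjecture and of log abundance have recently been announced in \cite{OAI1,OAI2}. They give the second structure theorem for $T_X$, and they are not used here. Specialness and foliations are related in \cite{AC} and \cite{PRT}, but in the direction transverse to the leaves. For foliations on surfaces one has the classification of Mendes, McQuillan and Brunella \cite{Me,McQ,Br}. Their description of foliations of Kodaira dimension one is the model for our Proposition \ref{J}. We know of no earlier construction of a core for foliations.

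The positivity we need comes from two theorems of Campana and P\u aun, recalled in \ref{CP}. Multiplicities attached to all divisorial valuations are borrowed from Abramovich's constellations \cite{Ab}. The comparison of a canonical class with the pull-back of an ample class in the pseudo-effective order comes from Campana--Peternell \cite{CPe} and Schnell \cite{Sch}. The map $r$ is a foliated form of the slope rational quotient of \cite{Ca16}.

The two constructions of the core in \cite{Ca} do not carry over directly. A special foliation may live on a manifold of general type, which obstructs the use of chains of special subvarieties. The product of two adapted fibrations need not be adapted, which obstructs the use of fibre products. We therefore construct the tower of Theorem B first, and deduce Theorem A from it. The main point is that $\F$ descends along $J$.

\medskip

In \S 1 we define the orbifold base of an adapted fibration, and prove an inequality (\ref{key}) on which everything else rests. In \S 2 we introduce special and general type fibrations. The additivity theorem is proved in \S 3. In \S 4 we construct $r$, $J$ and the core. In \S 5 we treat functoriality, \'etale covers, general fibres, K\"ahler manifolds and surfaces. Finally, \S 6 contains the two counterexamples mentioned in the abstract, and two questions.

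\section{\bf Orbifold Base of an Adapted Fibration}

\subsection{\bf A motivating example}

\begin{example}\label{motiv}
Let $X=C_1\times C_2$, where the $C_i$ are curves of genus at least $2$, with projections $p_i$. Let $\F'=\ker dp_2$, and let $\F$ be a foliation of rank one tangent to neither fibration. Both foliations map onto $T_{C_1}$, and both induce the zero foliation on the general fibre of $p_1$.

However, $K_{\F'}=p_1^*K_{C_1}$, whereas on every model $K_\F$ contains both $p_1^*K_{C_1}$ and $p_2^*K_{C_2}$, and is therefore big. The difference lies in the points where $\F$ is tangent to the fibres of $p_1$.
\end{example}

Relative notions must thus be defined by restricting $K_\F$ to the fibres. The foliation induced on the fibres does not carry enough information.

\subsection{\bf Fibrations and divisors}

We shall work on all models at once, and so use function fields. All fields are finitely generated over $\C$, unless otherwise stated. A {\bf model} of a field $M$ is a projective manifold $X$ with $\C(X)=M$. A subfield is {\bf closed} if it is algebraically closed in $M$. Closed subfields correspond to equivalence classes of fibrations on $X$, and inclusion corresponds to domination.

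A {\bf prime} of $M$ is the valuation $w:M^*\to\mathbb Z$ attached to a prime divisor on some model. Its local ring is $(\Oo_w,\mathfrak m_w)$. Let $L\subset M$ be a subfield. Either $w$ is trivial on $L$, and we call it {\bf horizontal over $L$}, or $w|_L=e(w/v)\,v$ for a prime $v$ of $L$ and an integer $e(w/v)\geq1$. Every prime of $L$ arises in this way.

A {\bf b-divisor} $D$ on $M$ is a $\mathbb Q$-valued function on primes which has finite support on each model $X$. We write $D_X$ for the resulting divisor on $X$. A function $\phi\in M$ has a polar b-divisor $P(\phi)$, given by $P(\phi)(w)=\max(0,-w(\phi))$. A b-divisor $D$ on $L$ has a pull-back $D^M$, given by $D^M(w)=e(w/v)D(v)$, and by $D^M(w)=0$ if $w$ is horizontal over $L$.

\begin{definition}
Let $E\subset M$ be a subfield, and let $X$ run through the models of $M$ which map holomorphically onto a model of $E$.

The b-divisor $D$ is {\bf pseudo-effective} (resp. {\bf big}) {\bf over $E$} if, for every $X$, the restriction of $D_X$ to the very general fibre is pseudo-effective (resp. big). We abbreviate pseudo-effective to {\bf psef}, and we omit $E$ when $E=\C$.

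We say that $D$ {\bf controls} $\phi\in M$ over $E$ if, for every $X$, there is $\varepsilon>0$ such that $D_X-\varepsilon P(\phi)_X$ is psef on the very general fibre. The set of these $\phi$ is denoted by $I_E(D)$.
\end{definition}

Every divisor on a point is considered big. The three properties depend only on the linear equivalence class of $D$, and only on its values at primes horizontal over $E$. They may be tested on sufficiently high models, since they are preserved by birational push-forward. They persist when $E$ is enlarged, since they are preserved by restriction to a very general member of a covering family.

\begin{lemma}\label{bdiv}
\begin{enumerate}
\item Let $L,E\subset M$, and let $D$ be a b-divisor on $L$. If $D$ is psef over $L\cap E$, then $D^M$ is psef over $E$. If $D$ controls $\phi\in L$ over $L\cap E$, then $D^M$ controls $\phi$ over $E$.
\item If $D$ is a b-divisor on $M$ which is psef over $E$, then $I_E(D)$ is a closed subfield containing $E$.
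\item Let $D$ be as in {\rm(2)}. If $E\subset L\subset I_E(D)$ and $D$ is big over $L$, then $D$ is big over $E$. In particular, $D$ is big over $E$ if and only if $I_E(D)=M$.
\end{enumerate}
\end{lemma}

{\bf Proof:} (1) Fix a model $X$ of $M$. Only finitely many prime divisors of $X$ are mapped into codimension $\geq2$ in a given model of $L$. So there is a model $Y$ of $L$ such that every prime divisor of $X$ dominates either $Y$ or a divisor of $Y$. Choose a model $u:X'\to X$ with a morphism $f:X'\to Y$. Then $(D^M)_X=u_*f^*D_Y$, and the same formula holds for $P(\phi)$. This gives both assertions over $L\cap E$, and hence over $E$.

(2) The b-divisors $P(\phi+\psi)$ and $P(\phi\psi)$ are at most $P(\phi)+P(\psi)$, and $P(1/\phi)\sim P(\phi)$. A root $\phi$ of a monic polynomial with coefficients $a_i$ satisfies $P(\phi)\leq\sum P(a_i)$. Finally, if $\phi\in E$, then $P(\phi)$ vanishes at horizontal primes.

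(3) Let $(\phi_i)$ be a transcendence basis of $L$. On a high model $X$, the divisor $H=\sum P(\phi_i)_X$ is the pull-back of a big divisor on a model of $L$. Thus $D_X+NH$ is big for large $N$. For small $\varepsilon>0$, the divisor $D_X-\varepsilon H$ is psef on the very general fibre over $E$. Now $D_X$ is a convex combination of these two divisors, with positive coefficients. For the last assertion take $L=M$. $\square$

\subsection{\bf Foliations and adapted fibrations}

A {\bf foliation} on $M$ is an $M$-subspace $\F\subset\Der_\C(M)$ which is stable under the bracket. On each model it defines a saturated subsheaf of the tangent sheaf. We let $T_{M/E}$ be the foliation of all derivations vanishing on $E$, and we put
$$\F_{/E}:=\F\cap T_{M/E}.$$
The foliations $T_{M/E}$ are the {\bf algebraically integrable} ones.

A subfield $L$ is {\bf adapted} if the image of $\F$ in $\Der(L,M)=M\otimes_L\Der(L)$ has the form $M\otimes_L\F_L$. Each element of $\F_L$ is then the restriction of an element of $\F$, so $\F_L$ is a foliation. A subfield of $L$ is adapted for $\F$ if and only if it is adapted for $\F_L$. If $E\subset L$, then $L$ is also adapted for $\F_{/E}$, and $(\F_{/E})_L=(\F_L)_{/E}$.

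\begin{lemma}\label{tangent}
Let $A$ be a closed subfield with $T_{M/A}\subset\F$. Then every closed subfield containing $A$ is adapted. If $A$ is minimal with these properties, then $\F_A$ contains no nonzero algebraically integrable foliation.
\end{lemma}

{\bf Proof:} It suffices to show that $A$ is adapted, since larger fields satisfy the same hypothesis. Let $a_1,\dots,a_s$ be a transcendence basis of $A$, and let $W\subset M^s$ be the image of $\F$ under $\partial\mapsto(\partial a_i)$. For $\theta\in T_{M/A}$ we have $[\theta,\partial]a_i=\theta(\partial a_i)$. So $W$ is stable under $\theta$, acting on the coordinates. It follows that $\theta$ kills the entries of the reduced echelon basis of $W$. These entries therefore lie in $A$.

If $T_{A/A'}\subset\F_A$ for a closed subfield $A'$ of $A$, then $T_{M/A'}\subset\F$. This gives the second assertion. $\square$

\subsection{\bf Multiplicities and the canonical divisor}

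A prime $w$ defines two lattices in $\F$:
$$\F_w=\{\partial\in\F:\partial\Oo_w\subset\Oo_w\},\qquad
\F_w^{\log}=\{\partial\in\F_w:\partial\mathfrak m_w\subset\mathfrak m_w\}.$$
The length $\epsilon_\F(w)$ of $\F_w/\F_w^{\log}$ is $0$ or $1$. We say that $w$ is {\bf invariant} if it is $0$. For $\omega\in\bigwedge^p\F^*$, let $\ord_w\omega$ (resp. $\ord^{\log}_w\omega$) be the least valuation of $\omega(\partial_1,\dots,\partial_p)$, for $\partial_i$ in $\F_w$ (resp. $\F_w^{\log}$).

\begin{definition}
An {\bf orbifold structure} is a function $m$ from the primes of $M$ to $\{1,2,\dots,\infty\}$ such that, on each model, $m(w)=1$ for all but finitely many non-invariant prime divisors. We call $(M,\F,m)$ a {\bf foliated orbifold}. Its {\bf canonical b-divisor} $\bK(\F)$ is the class of $\dv\omega$, where $\omega$ generates $\det\F^*$ and
\begin{equation}\label{div}
(\dv\omega)(w):=\ord_w\omega+\epsilon_\F(w)\Bigl(1-\frac1{m(w)}\Bigr)
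=\ord_w^{\log}\omega-\frac{\epsilon_\F(w)}{m(w)}.
\end{equation}
The {\bf orbifold base} of an adapted subfield $L$ is $(L,\F_L,m_L)$, where
$$m_L(v):=\min\{e(w/v)\,m(w):\ w\text{ above }v\}.$$
Its canonical b-divisor is denoted by $\bK_L$. In particular, $\bK_M=\bK(\F)$.
\end{definition}

On a model $X$ we thus have $\bK(\F)_X=K_\F+\Delta_X$, where $\Delta_X=\sum(1-1/m(Q))Q$ and $Q$ runs through the non-invariant prime divisors. A subfoliation $\G\subset\F$ will always carry the same function $m$. This is allowed because $\epsilon_\G\leq\epsilon_\F$.

Let us check that $m_L$ is an orbifold structure. Take a morphism of models $f:X\to Y$. There is a dense Zariski open set $X^0$, disjoint from $\Delta_X$, on which $f$ is smooth and $\F\to f^*\F_L$ is a surjection of vector bundles. If a non-invariant prime divisor of $Y$ meets $f(X^0)$, its preimage in $X^0$ is reduced and non-invariant. So its multiplicity is $1$. Notice also that $(m_L)_{L'}=m_{L'}$ for $L'\subset L$.

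If $T_{M/E}\subset\F$, then $\F$ is the full preimage of $\F_E$, and no prime horizontal over $E$ is invariant. Hence, on the general fibre $X_y$ over $E$,
\begin{equation}\label{adj}
\bK(\F)_X|_{X_y}\sim K_{X_y}+\Delta_X|_{X_y}.
\end{equation}

\begin{remark}\label{choices}
There are two natural orbifold structures on a foliated manifold. Theorems A and B were stated for $m\equiv1$. In that case $m_L$ is the multiplicity of \cite[\S1.1]{Ca}, which is unchanged by modifications of $X$ \cite[\S1.3]{Ca}. One can also put $m=\infty$ on invariant primes and $m=1$ on the others. Only the components of a fibre which are crossed by the leaves are then counted. The two choices agree for $\F=T_X$.
\end{remark}

\subsection{\bf Comparison of canonical divisors}

\begin{lemma}\label{log}
Let $L$ be adapted, let $\omega_L$ generate $\det\F_L^*$, and let $w$ lie above the prime $v$ of $L$, with $e=e(w/v)$. Then
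$$\epsilon_\F(w)\leq\epsilon_{\F_L}(v),\qquad \ord_w^{\log}\omega_L\geq e\,\ord_v^{\log}\omega_L .$$
Both are equalities if $M$ is finite over $L$.
\end{lemma}

{\bf Proof:} Let $\pi$ and $t=u\pi^e$ be uniformisers of $w$ and $v$. The lattices $(\F_L)_v$ and $(\F_L)^{\log}_v$ are direct summands of the corresponding lattices of $\Der(L)$. Restriction to $L$ therefore maps $\F_w$ into $\Oo_w\otimes(\F_L)_v$, and $\F_w^{\log}$ into $\Oo_w\otimes(\F_L)_v^{\log}$. This gives the second inequality.

If $v$ is invariant, then $\partial t/t\in\Oo_w$ for every $\partial\in\F_w$. Since $\partial t/t=\partial u/u+e\,\partial\pi/\pi$, the prime $w$ is invariant too.

In the finite case, the logarithmic derivations of $\Oo_w$ are generated by those of $\Oo_v$. Moreover, if $\partial\in(\F_L)_v$ and $\partial t$ is a unit, then $\pi^{e-1}\partial$ lies in $\F_w$ and maps $\pi$ to a unit. $\square$

\medskip

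In the next statement, neither $E$ nor the compositum $EL$ is assumed to be adapted.

\begin{proposition}\label{key}
Let $L$ be an adapted subfield, let $E$ be any subfield, and put $\G=\F_{/EL}$. Let $\omega_L$ and $\gamma$ generate $\det\F_L^*$ and $\det\G^*$. Choose $\phi_1,\dots,\phi_j\in E$ such that
$$\beta:=\omega_L\wedge d\phi_1\wedge\dots\wedge d\phi_j$$
generates $\det(\F/\G)^*$. Then, at every prime horizontal over $E$,
$$\dv(\beta\otimes\gamma)\ \geq\ (\dv\omega_L)^M+\dv\gamma .$$
In short: $\bK_M\geq(\bK_L)^M+\bK(\G)$ over $E$.
\end{proposition}

{\bf Proof:} The $\phi_i$ exist because the annihilator of $\G$ in $\F^*$ is spanned by $dL$ and $dE$. Let $w$ be horizontal over $E$. Then $\phi_i\in\Oo_w$, so each $d\phi_i$ is integral on $\F_w$. Since $\G_w$ is a direct summand of $\F_w$, we have
$$\ord_w(\beta\otimes\gamma)=\ord_w\beta+\ord_w\gamma,$$
and likewise for the logarithmic orders.

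Suppose that $w$ is also horizontal over $L$. Then $L\subset\Oo_w$, and so $\ord_w\beta\geq0$. We conclude by the first expression in \eqref{div}, since $\epsilon_\F\geq\epsilon_\G$.

Suppose now that $w$ lies above a prime $v$ of $L$, with index $e$. By Lemma \ref{log} and the inequality $m_L(v)\leq e\,m(w)$, we have
$$\ord_w^{\log}\beta\geq e\,\ord_v^{\log}\omega_L,\qquad
\frac{\epsilon_\F(w)}{m(w)}\leq e\,\frac{\epsilon_{\F_L}(v)}{m_L(v)}.$$
We conclude by the second expression in \eqref{div}, since $\ord_w^{\log}\gamma\geq(\dv\gamma)(w)$. $\square$

\section{\bf Special Fibrations and General Type Fibrations}

From now on, $(M,\F,m)$ is a foliated orbifold. Every adapted subfield carries its structure of orbifold base.

\begin{definition}\label{spec}
Let $L$ be an adapted subfield, and let $E\subset L$. We say that $L$ is of {\bf general type over $E$} if $\bK_L$ is big over $E$. The case $L=E$ is allowed.

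Let $E$ be closed and adapted. We say that $M$ is {\bf special over $E$} if $E$ is the only closed adapted subfield containing $E$ which is of general type over $E$.
\end{definition}

Special fibrations will be built from the following two kinds.

\begin{definition}\label{steps}
Let $E$ be closed and adapted.
\begin{enumerate}
\item $M$ is {\bf slope rationally connected over $E$} if $T_{M/E}\subset\F$, and there is no closed subfield $L\supsetneq E$ such that $\bK_L$ is psef over $E$.
\item $M$ is {\bf rigid over $E$} if $\bK_M$ is psef over $E$ and $I_E(\bK_M)=E$.
\end{enumerate}
\end{definition}

\begin{example}\label{ex}
We take $m\equiv1$.

(1) Let $\F=T_X$. A nonconstant fibration is of general type if and only if it is so in the sense of \cite[\S2.1]{Ca}, where the Kodaira dimension of a fibration is also a minimum over all models. So $T_X$ is special if and only if $X$ is. A fibration is special if and only if its very general fibre is. One direction is \ref{fibres} below, and the other follows from \cite[\S1.5]{Ca}.

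(2) The zero foliation is special, since $\bK_L\sim0$ for every $L$.

(3) Suppose that $\F$ has canonical singularities on $X$ and that $K_\F\equiv0$. Then $M$ is rigid over $\C$, hence special by \ref{tower}. This applies to linear foliations on abelian varieties.

(4) Let $E=\C(t)$ be closed in $M$, and let $\F$ be spanned by a derivation $\partial$ with $\partial t=1$. This is an algebraic differential equation, whose order is the transcendence degree of $M$ over $E$. The adapted fields containing $E$ are exactly the differential subfields. On the generic fibre, $\bK_M=\dv(dt)$ is the polar divisor of $\partial$.

An equation of order one is thus special over $E$ if and only if $\partial$ has no pole on the generic fibre. This is Fuchs's condition for the absence of movable branch points (see \cite{Ma}). Otherwise the equation is of general type over $E$.
\end{example}

\section{\bf Orbifold Additivity}

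\subsection{\bf Two theorems of Campana and P\u aun}

\begin{theorem}\label{CP}
\begin{enumerate}
\item {\rm(\cite[Theorems 1.1 and 4.7]{CP19}, with \cite{BDPP})} Let $\G$ be a foliation on a projective manifold. If $K_\G$ is not psef, then $\G$ contains a nonzero algebraically integrable foliation.
\item {\rm(\cite[Theorem 3.4]{CP19}; see also \cite{CP15} and \cite[\S4]{Dr})} Let $f:X\to Y$ be a fibration between projective manifolds. Assume that $f$ is smooth outside a simple normal crossing divisor of $Y$ whose preimage has simple normal crossings. Let $\Delta$ be a $\mathbb Q$-divisor with simple normal crossings and coefficients in $[0,1]$, all of whose components dominate $Y$. If $K_X+\Delta$ is psef on the very general fibre, then $K_{X/Y}+\Delta-D(f)$ is psef, up to an $f$-exceptional divisor.
\end{enumerate}
\end{theorem}

Here $D(f)=\sum(e_Q-1)Q$, where $Q$ runs through the prime divisors mapped onto a divisor of $Y$, and $e_Q$ is the multiplicity of $Q$ in $f^*f(Q)$. Up to an $f$-exceptional divisor, $K_{X/Y}-D(f)$ is the canonical divisor of the foliation $\ker df$.

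\subsection{\bf The additivity theorem}

The two statements combine through the usual splitting of a foliation into an algebraic and a transcendental part (compare \cite{Dr}).

\begin{proposition}\label{pos}
Let $E$ be any subfield such that $\bK_M$ is psef over $E$. Then $\bK(\G)$ is psef over $\C$, for every foliation $\G\subset\F_{/E}$.
\end{proposition}

{\bf Proof:} Let $A$ be a minimal closed subfield with $T_{M/A}\subset\G$. It contains $E$, since $T_{M/A}$ kills $E$. Hence $\bK_M$ is psef over $A$.

We first show that $\bK(T_{M/A})$ is psef. Fix a model $X$. By flattening and resolution, there is a model $u:X'\to X$ and a morphism $f:X'\to Y$ onto a model of $A$ with the following properties. The map $f$ is as in \ref{CP}(2), every $f$-exceptional divisor is $u$-exceptional, and the union of $u^{-1}(\Delta_X)$ with the exceptional locus of $u$ has simple normal crossings. This union contains the support of $\Delta_{X'}$.

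By \eqref{adj}, Theorem \ref{CP}(2) applies to $f$ and the horizontal part of $\Delta_{X'}$. So $\bK(T_{M/A})_{X'}$ is psef, up to an $f$-exceptional divisor. Pushing forward by $u$, we see that $\bK(T_{M/A})_X$ is psef.

Next, $\bK(\G_A)$ is psef, by Lemma \ref{tangent} and Theorem \ref{CP}(1). Apply Proposition \ref{key} to the foliation $\G$, with $A$ and $\C$ in the roles of $L$ and $E$. It gives
$$\bK(\G)\geq\bK(\G_A)^M+\bK(T_{M/A}).$$
Both terms on the right are psef, the first one by \ref{bdiv}(1). $\square$

\begin{theorem}\label{add}
Let $L$ be an adapted subfield.
\begin{enumerate}
\item If $\bK_M$ is psef over $L$, then $\bK_M-(\bK_L)^M$ is psef.
\item Let $E\subset L$. If $\bK_M$ is psef over $L$ and $\bK_L$ is psef over $E$, then $\bK_M$ is psef over $E$. The same holds with ``big'' in place of ``psef''.
\item Let $E$ be any subfield. If $\bK_M$ is psef over $E$ and $L$ is of general type over $L\cap E$, then $L\subset I_E(\bK_M)$.
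\end{enumerate}
\end{theorem}

{\bf Proof:} (1) By \ref{key} with $E=\C$, the difference is at least $\bK(\F_{/L})$. This is psef by \ref{pos}.

(3) By \ref{key} and \ref{pos}, the b-divisor $\bK_M-(\bK_L)^M$ is psef over $E$. By \ref{bdiv}(1), the b-divisor $(\bK_L)^M$ controls every element of $L$ over $E$. Hence so does $\bK_M$.

(2) The first assertion follows from (1) and \ref{bdiv}(1). In the big case we then get $L\subset I_E(\bK_M)$ from (3), and we conclude by \ref{bdiv}(3). $\square$

\section{\bf The Core}

In this section, $E$ is a closed adapted subfield of $M$.

\subsection{\bf The rational quotient}

\begin{proposition}\label{R}
There is a unique closed adapted subfield $R=R_E(M)$ containing $E$ such that:
\begin{enumerate}
\item $\bK_R$ is psef over $E$.
\item $R$ contains every adapted subfield $L$ for which $\bK_L$ is psef over $L\cap R$.
\end{enumerate}
Moreover, $M$ is slope rationally connected over $R$, and the general fibre over $R$ is a rationally connected variety.
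\end{proposition}

{\bf Proof:} Two fields satisfying (1) and (2) contain each other. This proves uniqueness.

Let $A$ be a minimal closed subfield with $T_{M/A}\subset\F_{/E}$. It contains $E$. By \ref{tangent} and \ref{CP}(1), the foliation $(\F_A)_{/E}$ has psef canonical b-divisor. By \ref{key}, applied in the field $A$ with $L=\C$, it follows that $\bK_A$ is psef over $E$. We can thus choose $R$ maximal among the closed fields which contain $A$ and satisfy (1). Recall that all closed fields containing $A$ are adapted.

Let $L$ be as in (2), and let $R'$ be the algebraic closure of $RL$ in $M$. It is adapted, since it contains $A$. Apply \ref{key} in the field $R'$, with $R$ in the role of $E$. The foliation $\G$ is then zero, so $\bK_{R'}\geq(\bK_L)^{R'}$ over $R$. By \ref{bdiv}(1), $\bK_{R'}$ is psef over $R$. By \ref{add}(2), it is psef over $E$. Maximality gives $R'=R$, which proves (2).

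We have $T_{M/R}\subset T_{M/A}\subset\F$. Together with (2), this shows that $M$ is slope rationally connected over $R$.

Finally, let $L\supset R$ be the field of the usual relative maximal rationally connected quotient. The very general fibre of $L$ over $R$ is not uniruled \cite{GHS}, so it has psef canonical divisor \cite{BDPP}. By \eqref{adj}, $\bK_L$ is psef over $R$. Hence $L=R$. $\square$

\subsection{\bf The numerical Iitaka fibration}

Assume that $\bK_M$ is psef over $E$. Define closed subfields by
$$E_0=E,\qquad E_{i+1}=I_{E_i}(\bK_M).$$
This increasing sequence is stationary. We denote its limit by $J=J_E(M)$.

\begin{proposition}\label{J}
\begin{enumerate}
\item $J$ is adapted, and $M$ is rigid over $J$.
\item $J=M$ if and only if $M$ is of general type over $E$.
\item $J$ contains every adapted subfield $L$ which is of general type over $L\cap E$.
\end{enumerate}
\end{proposition}

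{\bf Proof:} (1) By construction, $\bK_M$ is psef over $J$ and $I_J(\bK_M)=J$. So we only have to show that $J$ is adapted.

Put $\G=\F_{/J}$, and let $p$ be the rank of $\F/\G$. Let $\phi_1,\dots,\phi_s$ be a transcendence basis of $J$, and let $W\subset M^s$ be the image of $\F$ under $\partial\mapsto(\partial\phi_i)$. The Pl\"ucker coordinates of $W$ are the elements
$$\beta_I=d\phi_{i_1}\wedge\dots\wedge d\phi_{i_p}\ \in\ \det(\F/\G)^*.$$
We must show that the ratio $c=\beta_{I'}/\beta_I$ of two nonzero coordinates lies in $J$.

Let $\gamma$ generate $\det\G^*$, and put $D=\dv(\beta_I\otimes\gamma)-\dv\gamma$. Apply \ref{key} with $L=\C$ and with $J$ in the role of $E$, first to $\beta_I$ and then to $\beta_{I'}$. At every prime $w$ horizontal over $J$, we get
$$D(w)\geq0\qquad\text{and}\qquad D(w)+w(c)\geq0 .$$
Thus $D\geq P(c)$ at these primes. In other words,
$$\bK_M-P(c)\geq\bK(\G)\quad\text{over }J.$$
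The right-hand side is psef by \ref{pos}. Therefore $c\in I_J(\bK_M)=J$.

(2) If $\bK_M$ is big over $E$, then $E_1=M$. Conversely, if $J=M$, then $\bK_M$ is big over $E_i$ for large $i$. By \ref{bdiv}(3), bigness over $E_{i+1}$ implies bigness over $E_i$.

(3) By \ref{add}(3), we have $L\subset E_1$. $\square$

\subsection{\bf The decomposition theorem}

\begin{theorem}\label{dec}
Let $(M,\F,m)$ be a foliated orbifold, let $E$ be a closed adapted subfield, and let $n$ be the transcendence degree of $M$ over $E$. Put
$$M_0=M,\qquad M_{i+1}=J_E\bigl(R_E(M_i)\bigr),\qquad C=C_E(M):=M_n .$$
\begin{enumerate}
\item $C$ is of general type over $E$.
\item $C$ contains every adapted subfield $L$ which is of general type over $L\cap E$.
\item $M$ is special over $C$.
\item $C$ is contained in every closed adapted subfield $E'\supset E$ over which $M$ is special.
\item $C$ is the only closed adapted subfield containing $E$ which satisfies both {\rm(1)} and {\rm(3)}.
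\end{enumerate}
We call $C$ the {\bf core} of $(M,\F,m)$ over $E$.
\end{theorem}

{\bf Proof:} (1) The $M_i$ form a decreasing sequence of closed adapted fields containing $E$. The transcendence degree drops at each step until the sequence becomes constant. Hence $M_{n+1}=M_n$. This means that $R_E(C)=C$ and $J_E(C)=C$, and we apply \ref{J}(2).

(2) Suppose that $L\subset M_i$. The foliation and the multiplicities induced on $L$ by $M_i$, or by $R_E(M_i)$, are those induced by $M$. We get $L\subset R_E(M_i)$ from \ref{R}(2), and then $L\subset M_{i+1}$ from \ref{J}(3).

(3) Let $L\supset C$ be adapted and of general type over $C$. By (1) and \ref{add}(2), it is of general type over $E$. So $L=C$ by (2).

(4) Apply (1) and (2) over $E'$. Since $M$ is special over $E'$, assertion (1) gives $C_{E'}(M)=E'$. The field $C$ is of general type over $E$, hence over $C\cap E'$. So (2) gives $C\subset E'$.

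(5) Such a field is contained in $C$ by (2), and it contains $C$ by (4). $\square$

\medskip

Taking $E=\C$ and $m\equiv1$, we obtain Theorem B, together with the existence, the uniqueness and assertion (1) in Theorem A.

\subsection{\bf Special foliations as towers}

\begin{corollary}\label{tower}
$M$ is special over $E$ if and only if there is a chain of closed adapted subfields
$$E=L_0\subset L_1\subset\dots\subset L_s=M$$
in which each $L_i$ is slope rationally connected or rigid over $L_{i-1}$.
\end{corollary}

{\bf Proof:} If $M$ is special over $E$, then $C_E(M)=E$. The fields $M_i$ and $R_E(M_i)$ then form such a chain.

Conversely, each step of such a chain is special. This follows from the definition for the first kind, and from \ref{add}(3) for the second. Let $L\supset E$ be adapted and of general type over $E$. If $L\subset L_i$, then $L\subset L_{i-1}$, by assertions (2) and (4) of \ref{dec} applied to $L_i$. By descending induction, $L=E$. $\square$

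\section{\bf Geometric Consequences}

\subsection{\bf Functoriality}

\begin{proposition}\label{funct}
Let $(M',\F',m')$ be a foliated orbifold containing $M$ as an adapted subfield. Assume that $\F'_M=\F$ and $m'_M\geq m$. Then $C_\C(M)\subset C_\C(M')$. In particular, if $M'$ is special, so is $M$.
\end{proposition}

{\bf Proof:} Increasing the multiplicities increases the canonical b-divisor. So $C_\C(M)$ remains of general type for the structure induced by $m'$. Apply \ref{dec}(2). $\square$

\medskip

The condition $m'_M\geq m$ is automatic when $m\equiv1$.

\subsection{\bf Finite \'etale covers}

\begin{theorem}\label{etale}
Let $E\subset M$ be closed and adapted. Let $M'$ be a finite Galois extension of $M$, with the foliation $M'\otimes\F$ and an orbifold structure $m'$. Assume that
$$e(w'/w)\,m'(w')=m(w)$$
for every prime $w'$ horizontal over $E$. Let $E'$ be the algebraic closure of $E$ in $M'$. Then $C_{E'}(M')$ is the algebraic closure of $C_E(M)$ in $M'$.
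\end{theorem}

{\bf Proof:} Write $C'$ and $C$ for the two cores. Only primes horizontal over $E$ play a role. On these, $m'$ is Galois invariant and induces $m$. So $C\subset C'$ by \ref{dec}(2), and $C'$ is Galois stable by uniqueness.

Put $C_0=C'\cap M$, so that $C'$ is finite and Galois over $C_0$. The foliation of $C'$ is Galois stable, and hence descends to $C_0$. Thus $C_0$ is adapted.

Let $v$ be a prime of $C_0$ horizontal over $E$. The primes $v'$ of $C'$ above it are conjugate, and therefore $m_{C_0}(v)=e(v'/v)\,m'_{C'}(v')$ for each of them. By \eqref{div} and the equalities in \ref{log}, we get $\bK_{C'}=(\bK_{C_0})^{C'}$ at all primes horizontal over $E$.

Now normalise any model of $C_0$ in $C'$. A divisor is big if its pull-back by a finite surjective map is big. So $C_0$ is of general type over $E$, and $C_0\subset C$. $\square$

\medskip

With $m\equiv m'\equiv1$, this applies to a finite \'etale Galois cover of $X$. The case of an arbitrary finite \'etale cover follows by taking the Galois closure. Assertion (3) of Theorem A is thus proved.

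\subsection{\bf The general fibre of a special fibration}

\begin{theorem}\label{fibres}
If $(M,\F,m)$ is special over $E$, then so is $(M,\F_{/E},m)$. If moreover $m\equiv1$, the very general fibre $(X_y,\F\cap T_{X_y})$ over $E$ is special.
\end{theorem}

{\bf Proof:} Put $\G=\F_{/E}$, and consider the chain formed by the fields $M_i$ and $R_i=R_E(M_i)$ of \ref{dec}. These fields are adapted for $\G$. We show that each step keeps its kind when $\F$ is replaced by $\G$. The first assertion will then follow from \ref{tower}.

We have $T_{M_i/R_i}\subset\G_{M_i}$. By \eqref{adj}, the canonical b-divisors of the intermediate fields are the same over $R_i$ for $\F$ and for $\G$. So $M_i$ remains slope rationally connected over $R_i$.

Next, $\bK_{R_i}$ is psef over $E$. By \ref{pos}, $\bK(\G_{R_i})$ is psef. By \ref{key} with $L=\C$, it is at most $\bK_{R_i}$ over $E$. So every function which it controls over $M_{i+1}$ is also controlled by $\bK_{R_i}$. Hence $R_i$ remains rigid over $M_{i+1}$.

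Now let $m\equiv1$, and let $E'$ be a finite Galois extension of $E$. The field $M'=M\otimes_EE'$ is unramified over $M$ at all primes horizontal over $E$. By \ref{etale}, $(M',M'\otimes\G)$ is special over $E'$.

The derivations in $\G$ are $E$-linear, so $\G$ defines a foliation on the geometric generic fibre $X_{\bar E}$. A nonconstant fibration of general type of this foliated variety would be defined over some $E'$. Models over $E'$ extend to models over $\bar E$, with the same canonical divisors and the same multiplicities. We would thus contradict the specialness of $M'$ over $E'$. Hence $(X_{\bar E},\G)$ is special.

Finally, all the data are defined over a countable subfield of $\C$. A very general fibre, with its foliation, is therefore obtained from $(X_{\bar E},\G)$ by an isomorphism of fields $\bar E\cong\C$ (see \cite[Lemma 2.1]{Vi}). Such an isomorphism preserves specialness. $\square$

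\medskip

This completes the proof of Theorem A. The converse of \ref{fibres} is false for foliations. In Example \ref{motiv}, both projections are of general type for $\F$ and have special fibres, but the core of $\F$ is the identity.

\subsection{\bf K\"ahler manifolds}\label{kahler}

Let $\F$ be a foliation on a compact K\"ahler manifold $X$. The definitions given in the introduction keep their meaning.

The algebraic reduction of $X$ is adapted, since the ratios of the Pl\"ucker coordinates of the image of $\F$ are meromorphic functions on $X$. Its multiple fibres define an orbifold structure $m$ on $M=\C(X)$. By \cite[\S1.6]{Ca}, for a closed subfield $L\subset M$, the function $m_L$ gives the multiplicities of the corresponding fibration of $X$.

The base of a fibration of general type is Moishezon. So is any base which is of general type relative to a Moishezon one. Thus only subfields of $M$ are involved, and Theorem \ref{dec} gives:

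\begin{corollary}
A foliation on a compact K\"ahler manifold has a unique adapted fibration which is special and is either of general type or constant.
\end{corollary}

We do not prove the analogue of \ref{fibres} for non-projective $X$. For $\F=T_X$ it is in \cite{Ca}.

\subsection{\bf Surfaces and differential equations}

Let $\F$ have rank one on a projective surface, with $m\equiv1$. By uniqueness and the computation in \ref{ex}(4), there are three cases.
\begin{enumerate}
\item $\F$ is of general type, and its core is the identity.
\item $\F$ is everywhere transverse to the general fibre of a fibration onto a curve, whose orbifold base is of general type. This fibration is the core.
\item $\F$ is special.
\end{enumerate}

\begin{example}\label{hilb}
Let $\F$ be one of the two tautological foliations on a compact irreducible quotient of the bidisc by a torsion-free lattice. It is smooth, $K_\F$ is nef, and $\kappa(K_\F)=-\infty$ \cite[Chapter 9]{Br}. A nonconstant fibration of general type would give sections of a multiple of $K_\F$, by \ref{key}. So $\F$ is special. It has no Iitaka fibration, and no rational curve is tangent to it. Theorem B is therefore false with the usual Iitaka fibration in place of $J$.
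\end{example}

For a differential equation as in \ref{ex}(4), all the maps $r$ are identities, since $\F_{/E}=0$. Theorem \ref{dec} then takes the following form.

\begin{corollary}
The differential field of an algebraic differential equation of order $n$ has a largest differential subfield of general type over $\C(t)$. It is obtained from this subfield by a canonical chain of at most $n$ rigid differential extensions.
\end{corollary}

\section{\bf Counterexamples and Questions}

Two further properties of the core in \cite{Ca} are that it is almost holomorphic, and that it can be defined by sheaves of differential forms. The first is lost for singular foliations. Indeed, pull back a foliation of general type on $\mathbb P^2$ by a linear projection $\mathbb P^3\mero\mathbb P^2$. By uniqueness, the core is this projection. We shall see that the second is lost even for smooth foliations. Before that, we show that integrability is needed.

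\subsection{\bf Non-integrable distributions}

Definition \ref{spec} makes sense for any subspace of $\Der(M)$.

\begin{proposition}
There is a projective threefold with a subbundle $V\subset T_X$ having two distinct fibrations which are both special and of general type.
\end{proposition}

{\bf Proof:} Let $S=C_1\times C_2$, where the $C_i$ have genus at least $2$. Let $\pi:X\to S$ be the bundle of tangent lines. Let $V$ be the contact distribution, whose value at a point $x$ is the preimage under $d\pi$ of the line $x$. The two maps $X\to C_i$ are adapted and of general type. We show that $X\to C_1$ is special. The other case is symmetric.

Let $\ell$ be a general fibre of $\pi$. The sequence $0\to T_{X/S}\to V\to\Oo(-1)\to0$ gives $K_V\cdot\ell=-1$. So $X$ itself is not of general type over $C_1$.

Let $g:X\mero Y$ be an adapted fibration over $C_1$ onto a surface. Since $\pi$ is not adapted, $g$ does not contract $\ell$. So $V$ maps onto $T_Y$, and $\ell$ maps onto a general fibre $Y_c$ of $Y\to C_1$. The curve $\ell$ avoids the indeterminacy locus of $g$. It also avoids the $g$-exceptional divisors, which lie over finitely many points of $C_1$.

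Above a point of $Y_c$ of multiplicity $\mu$, every ramification index of $\ell\to Y_c$ is therefore at least $\mu$. Hurwitz's formula gives $\deg(K_{Y_c}+\Delta_Y|_{Y_c})<0$. Hence $Y$ is not of general type over $C_1$. $\square$

\subsection{\bf Bogomolov sheaves}

Let $f:X\mero Y$ be adapted, with image foliation $\Hh$ of rank $p$. Let $F_f$ be the saturation of $f^*K_\Hh$ in $\bigwedge^p\F^*$. For $\F=T_X$, this sheaf has the Kodaira dimension of the orbifold base \cite[\S1.4]{Ca}.

One might therefore call $f$ {\bf of general type for $F_f$} if some power of $F_f$ contains the pull-back of an ample line bundle on $Y$. The relative notion, and specialness, would be defined accordingly.

\begin{proposition}
There is a smooth foliation on a projective manifold for which, with these definitions, the highest fibration of general type is not special.
\end{proposition}

{\bf Proof:} Let $Z\to B$ be a Kodaira fibration, that is, a smooth non-isotrivial family of curves of genus at least $2$ over a projective curve. Then $K_{Z/B}$ is ample. Take a line bundle $N$ on $B$ of degree so large that $K_{Z/B}-N$ is not psef and $N^2$ is generated by two sections $s_1,s_2$. We omit pull-backs from the notation.

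Let $P\to B$ be the total space of $N$, completed by a section at infinity $\Sigma$. Let $y$ be the tautological section of $N$ on $P\setminus\Sigma$. We have $K_{P/B}=-2\Sigma-N$. Let $T$ be an abelian surface, with a basis $\alpha_1,\alpha_2$ of holomorphic $1$-forms. Put
$$Y=Z\times_BP,\qquad X=Y\times T.$$
Let $\F\subset T_{X/B}$ be the kernel of the $N^2$-valued relative form
$$s_1\alpha_1+s_2\alpha_2-d(y^2).$$
This form is closed on the fibres over $B$, so $\F$ is a foliation. In the coordinate $x=1/y$ it is defined by $x^3(s_1\alpha_1+s_2\alpha_2)+2\,dx$. Hence $\F$ is smooth.

The projections $f:X\to Y$ and $g:X\to Z$ are adapted. The image of $\F$ in $T_{Y/B}$ is $T_{Z/B}\oplus T_{P/B}(-3\Sigma)$. Therefore
$$F_g=K_{Z/B},\qquad F_f=K_{Z/B}+\Sigma-N .$$
So $g$ is of general type for $F_g$, and $f$ is of general type for $F_f$ relative to $Z$. But for every $k>0$,
$$H^0(X,kF_f)=\bigoplus_{j=0}^kH^0\bigl(Z,kK_{Z/B}-(k+j)N\bigr)=0 .$$
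Thus $f$ is not of general type for $F_f$.

The foliation is invariant under translations of $T$, so it is a trivial bundle on each fibre of $f$. The ratio of two proportional global tensors along $\F$ is then constant on the general fibre of $f$. Consequently, any fibration $h$ which is of general type for $F_h$ is dominated by $f$.

Suppose that such an $h$ is not dominated by $g$. The b-divisor $\bK(\F)$ is psef, since $\F$ is smooth and $K_\F=F_f+2N=K_{Z/B}+\Sigma+N$. This alone does not exclude $h$, so we compute. Let $\G$ be the kernel of $dh$ on $\F$, and let $\G'\subset T_{Y/B}$ be its image. Since $h\neq f$, the fibres of the map induced by $h$ on $Y$ have positive dimension.

If $\G'=0$, then $F_h=F_f$, which has no sections. If $\G'=T_{Y/B}$, then $F_h$ is trivial. So $\G'$ has rank one, and $F_h$ is the pull-back of a saturated line subsheaf of
$$K_{Z/B}\oplus\Oo_Y(\Sigma-N).$$
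No positive multiple of $\Sigma-N$ has sections, so this subsheaf projects to zero in the second summand. Hence $F_h=K_{Z/B}$. All sections of its powers come from $Z$, and $h$ is dominated by $g$ after all.

So $g$ is the highest fibration of general type in this sense. It is not special, because of $f$. $\square$

\medskip

The cause is the coefficient $3$ of $\Sigma$, which comes from an irregular singularity of the connection defined by $\F$. The coefficients of an orbifold base never exceed $1$, and this is what allowed us to use \ref{CP}(2).

\subsection{\bf Two questions}

\begin{question}
The canonical divisor of the core is big on every model. Is there a single model whose pluricanonical sections remain regular on all higher ones? For $\F=T_X$ and $m\equiv1$, a neat model has this property \cite[\S1.4]{Ca}.
\end{question}

\begin{question}
Give $\F$ the second orbifold structure of \ref{choices}. If the general leaf of $\F$ is covered by an affine space, is $\F$ special? Is a differential equation with the Painlev\'e property special over $\C(t)$? Positive answers would be foliated versions of the orbifold Kobayashi--Ochiai theorem of \cite[\S8]{Ca}.
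\end{question}

\end{document}
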